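\documentclass{amsart}
\usepackage{amsmath,amssymb,stmaryrd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pow}[1]{\llbracket #1\rrbracket}
\newcommand{\spec}[1]{\mathrm{Spec}(#1)}
\newcommand{\ploc}{\pi_1^{\mathrm{loc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Finite local fundamental groups}
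\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite groups which occur as the local \'etale fundamental group of a normal surface singularity in characteristic $p$. They are exactly the groups with a two-dimensional representation in characteristic $p$ on which no non-trivial element of order prime to $p$ fixes a non-zero vector. We also determine, in every dimension and in both equal and mixed characteristic, the finite groups acting on a regular local ring with an isolated fixed point, together with all of their possible tangent representations. The only condition is that the norm element of each subgroup of prime order should act as zero. The two lists agree in dimension two precisely when $p$ is odd.
\end{abstract}

\maketitle

\section{Introduction}

Over the complex numbers, the normal surface singularities with finite local fundamental group are completely understood. By Mumford's theorem \cite{Mum61} the universal cover of such a singularity is smooth, and any finite group action on a smooth germ can be linearised. The groups which occur are therefore the finite subgroups of $\GL_2(\C)$ acting freely on $\C^2\setminus\{0\}$, see \cite{Pri67,Bri68}. In higher dimensions, linearisation similarly turns the study of isolated quotient singularities into a problem of representation theory, which is solved by the classification of spherical space forms due to Zassenhaus, Vincent and Wolf \cite{Wol67}.

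Both steps of this argument break down in characteristic $p$. There are many simply connected singularities, for example the purely inseparable covers of a smooth germ, and actions of order divisible by $p$ need not be linearisable. In fact a linear automorphism of order $p$ always fixes a line, so that a wild action with an isolated fixed point is \emph{never} linear. One is thus left with two separate problems. Which finite groups are local fundamental groups of normal surface singularities? And which finite groups act on a regular local ring of given dimension with an isolated fixed point?

The study of these problems goes back to Artin, who described the wild involutions of $k\pow{x,y}$ with an isolated fixed point \cite{Art75}, and computed the local fundamental groups of the rational double points \cite{Art77}. His list already contains groups which are impossible over $\C$, namely dihedral groups in characteristic $2$. Wild actions of $\Z/p\Z$ were subsequently constructed and studied by Peskin \cite{Pes83} and by Lorenzini and Schr\"oer \cite{LS20}. On the tame side, the prime-to-$p$ quotient of the local fundamental group was investigated by Grothendieck and Murre \cite{GM71} and by Cutkosky and Srinivasan \cite{CS93}, and the isolated quotient singularities attached to linearly reductive group schemes were classified by Liedtke, Martin and Matsumoto \cite{LMM21}. Actions with an isolated fixed point on arbitrary regular local rings are also the setting for Serre's higher dimensional Artin characters \cite{Ser60}. As far as we are aware, however, both problems have remained open for general groups of order divisible by $p$.

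In this article we solve them. The answers are again in terms of linear representations, although these representations need not be faithful, and the actions themselves are not linear. Following some preliminaries in \S\ref{prelim} we state the results in \S\ref{state}. Writing $k$ for the algebraically closed residue field, they can be summarised as follows.
\begin{enumerate}
\item A $k$-linear representation $V$ of a finite group $G$ is the tangent representation of an action with an isolated fixed point on a regular local ring if and only if $\sum_{g\in C}g$ kills $V$ for every subgroup $C$ of prime order. The ring can be taken to have either equal or mixed characteristic.
\item A finite group is the local fundamental group of a normal surface singularity over $k$ if and only if it has a two-dimensional $k$-linear representation in which no non-trivial element of order prime to $p$ has the eigenvalue $1$.
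\end{enumerate}
For example, every extension of $\SL_2(\mathbb F_{p^r})$ by a finite $p$-group is the local fundamental group of a surface singularity.

The equicharacteristic case of (1) is treated in \S\ref{equi}. We embed $V$ in a free $k[G]$-module and deform it generically as an invariant subvariety. This is a local variant of the Godeaux--Serre construction \cite{Ser58}, and the point is that the fixed locus of a subgroup $H$ then has expected dimension $\dim H^0(H,V)-\dim H^1(H,V)$. In \S\ref{mixed} we move these actions to mixed characteristic by Newton's method, in the spirit of Deligne's comparison of close local fields \cite{Del84}.

The restriction on the group in (2) is proved in \S\ref{surf1}. Here there is no smooth cover whose tangent space could supply the representation, and we build it instead from the action on a resolution. The main step is an algebraic substitute for Milnor's theorem \cite{Mil57} on involutions in groups acting freely on spheres. For odd $p$ the converse follows from (1). For $p=2$ some groups can only occur with a singular universal cover, and we construct such covers in \S\ref{surf2}.

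\subsection*{Notations and conventions}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ with Witt ring $W$, and $G$ is a finite group. Representations are $k$-linear, non-zero and finite dimensional, and we put $h^i(H,V)=\dim_kH^i(H,V)$. A \emph{$p'$-element} or \emph{$p'$-group} is one of order prime to $p$. By a \emph{germ} we mean a complete, normal, Noetherian local ring of positive dimension with residue field $k$. It may have equal or mixed characteristic, and is canonically a $W$-algebra. Group actions on germs are always assumed to be trivial on $k$, and are hence $W$-linear.

\section{Preliminaries on group actions and local fundamental groups}\label{prelim}

Let $(O,\m)$ be a Noetherian local $W$-algebra with residue field $k$, and $g$ a $W$-linear automorphism. We write $I_g$ for the ideal generated by all $ga-a$, which defines the fixed scheme of $g$. If $x_1,\ldots,x_n$ generate $\m$, then they generate each $O/\m^N$ as a $W$-algebra, so that
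\begin{equation}\label{fix}
I_g=(gx_1-x_1,\ldots,gx_n-x_n).
\end{equation}
If an abelian $p'$-group acts on $O$, then by averaging we can choose minimal generators of $\m$ which are simultaneous eigenvectors, and $I_g$ is generated by those on which $g$ has eigenvalue different from $1$. In particular, for a faithful action of a finite group on $O$, the kernel of the action on $\m/\m^2$ is a $p$-group.

\begin{definition}
An action of $G$ on a germ $(S,\m)$ is \emph{free} if $I_g$ is $\m$-primary for all $g\neq1$, in other words if it is free on the punctured spectrum. The \emph{tangent representation} of an action is $(\m/\m^2)^\vee$.
\end{definition}

For any action, $S^G$ is a germ and $S$ is finite over it. If $\fq$ is a prime of $S$ with inertia group $H=\{g: I_g\subset\fq\}$, then $S^H$ is \'etale over $S^G$ at the image of $\fq$ \cite[Expos\'e V, \S2]{SGA1}. Thus a free action gives an \'etale $G$-torsor of punctured spectra.

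The local fundamental group $\ploc(R)$ of a germ $R$ is the \'etale fundamental group of its punctured spectrum. Normalising $R$ in the universal cover, we see that $\ploc(R)\cong G$ if and only if $R=S^G$ for a free action on a germ $S$ with $\ploc(S)=1$. Regular germs of dimension at least two satisfy $\ploc(S)=1$ by the Zariski--Nagata purity theorem.

\section{Statement of the results}\label{state}

\begin{definition}
Let $V$ be a representation of $G$.
\begin{enumerate}
\item We call $V$ \emph{semiregular} if no non-trivial $p'$-element of $G$ has the eigenvalue $1$ on $V$.
\item We call $V$ \emph{norm-null} if $\sum_{g\in C}g$ acts as zero on $V$ for every subgroup $C\subset G$ of prime order.
\end{enumerate}
\end{definition}

Semiregularity can be tested on elements of prime order, and $V$ is norm-null if and only if it is semiregular and no element of order $p$ has a Jordan block of size $p$. Semiregular representations have been studied for other reasons by Guralnick and Wiegand \cite{GW92}.

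\begin{theorem}\label{main1}
For an $n$-dimensional representation $V$ of $G$, the following are equivalent.
\begin{enumerate}
\item $V$ is norm-null.
\item $V$ is the tangent representation of a free action on $k\pow{x_1,\ldots,x_n}$.
\item $V$ is the tangent representation of a free action on a regular germ of mixed characteristic.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
The following are equivalent.
\begin{enumerate}
\item $G$ has a two-dimensional semiregular representation.
\item $G\cong\ploc(R)$ for a two-dimensional germ $R$ of characteristic $p$.
\item $G\cong\ploc(R)$ for a two-dimensional germ $R$ of any characteristic.
\end{enumerate}
If these hold and $p$ is odd, then $R$ can be chosen to be the quotient of a regular germ by a free action, in either equal or mixed characteristic.
\end{theorem}

When $n=1$, Theorem \ref{main1} is the familiar description of inertia groups as extensions of cyclic groups by $p$-groups. When $p$ does not divide $|G|$, both theorems give back the lists from characteristic zero. Let us spell out some consequences in the wild case, saying that a group \emph{occurs} if it satisfies the conditions of Theorem \ref{main2}.

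\begin{corollary}\label{cor}
\begin{enumerate}
\item If $P\subset G$ is a normal $p$-subgroup, then $G$ occurs if and only if $G/P$ does.
\item Every finite subgroup of $\SL_2(k)$ occurs. Every group which occurs is an extension of a finite subgroup of $\GL_2(k)$ by a $p$-group.
\item Let $m>1$ be odd. The dihedral group of order $2m$ occurs if and only if $p=2$ or $m$ is a power of $p$. When $p=2$ it does not act freely on a regular germ of any dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
Semiregularity is unchanged by semisimplification, $P$ acts trivially on semisimple representations, and $p'$-elements of $G/P$ lift to $p'$-elements of $G$. This gives (1). For (2), a $p'$-element of $\SL_2(k)$ with the eigenvalue $1$ is trivial, and the kernel of a semiregular representation is a $p$-group.

In (3), the group is generated by involutions. If $p$ is odd these act by $-1$ on a semiregular representation, so that the rotations act trivially and $m$ is a power of $p$. The converse follows from (1) and (2). If $p=2$ the group embeds in $\SL_2(k)$. On a norm-null representation, however, the involutions and hence the rotations would act trivially, contradicting semiregularity.
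\end{proof}

\section{Free actions in equicharacteristic}\label{equi}

Here we prove that (1) and (2) in Theorem \ref{main1} are equivalent, and that (3) implies (1). The necessity of the norm condition is quickly dealt with.

\begin{lemma}\label{nec}
The tangent representation of a free action on a regular germ is norm-null.
\end{lemma}

\begin{proof}
Otherwise there is a subgroup $C=\langle g\rangle$ of prime order, and $x\in\m$, such that $x_1=\sum_{h\in C}hx$ does not lie in $\m^2$. Complete $x_1$ to a regular system of parameters $x_1,\ldots,x_n$. As $gx_1=x_1$, the ideal $I_g$ is generated by $n-1$ elements by \eqref{fix}, so it is not $\m$-primary.
\end{proof}

For the converse, fix a representation $V$ of dimension $n$, and for $H\subset G$ set
\[ e(H)=h^0(H,V)-h^1(H,V). \]

\begin{proposition}\label{bertini}
There is an affine $G$-scheme $Z$ of finite type over $k$, with a smooth fixed point $0$ whose tangent representation is $V$, such that for every $H\subset G$ the locus in $Z\setminus\{0\}$ with stabiliser exactly $H$ has dimension at most $e(H)$. It is empty if $e(H)<0$.
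\end{proposition}

\begin{proof}
Embed $V$ in the free $k[G]$-module $P=V\otimes k[G]$ by $v\mapsto v\otimes\sum_gg$, and let $\mathrm{pr}:P\to Q=P/V$ be the projection. Since $H^1(H,P)=0$, the long exact sequence gives
\[ \dim P^H-\dim Q^H=e(H). \]
Let $\mathcal C$ be the space of $G$-equivariant polynomial maps $P\to Q$ vanishing to order at least two at the origin. We claim that for every non-zero $w\in P$, with stabiliser $H$, evaluation at $w$ maps $\mathcal C$ onto $Q^H$.

Indeed, choose a polynomial $f$ with $f(w)=1$ which vanishes at the other points of $Gw$, and to order at least two at $0$. Replacing $f$ by $\prod_{h\in H}hf$, we may assume that it is $H$-invariant. For $v\in Q^H$, the map $\sum_{g\in G/H}(gf)\,gv$ then belongs to $\mathcal C$ and sends $w$ to $v$.

The module $\mathcal C$ is finitely generated over the ring of invariant polynomials. If $L$ is the $k$-span of a finite set of generators, then all of the evaluation maps $L\to Q^H$ are still surjective. Let $P_H\subset P^H$ be the open set of non-zero points with stabiliser exactly $H$. The incidence variety
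\[ \{(w,F)\in P_H\times L : \mathrm{pr}(w)+F(w)=0\} \]
has fibres over $P_H$ which are affine subspaces of codimension $\dim Q^H$ in $L$. Its dimension is therefore at most $\dim L+e(H)$, and its fibre over a general $F\in L$ has dimension at most $e(H)$. Choose $F$ which is general for every $H$, and let $Z$ be the zero scheme of $\mathrm{pr}+F$. The derivative of this map at $0$ is $\mathrm{pr}$, so $Z$ is smooth at $0$ with tangent space $V$.
\end{proof}

It remains to relate $e(H)$ to the norm condition.

\begin{lemma}\label{expdim}
Suppose that $V$ is semiregular, that $H\neq1$ and that $e(H)>0$. Then $H$ is a $p$-group, $|H|\leq\dim V$, and every element of $H$ of order $p$ has a Jordan block of size $p$ on $V$.
\end{lemma}

\begin{proof}
Since $V^H\neq0$, semiregularity forces $H$ to be a $p$-group. Its only indecomposable injective module is then $k[H]$, so a minimal injective resolution of $V$ begins
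\[ 0\to V\to k[H]^a\overset{\phi}{\to} k[H]^b \]
with $a=h^0(H,V)>b=h^1(H,V)$. Hence $\dim V\geq(a-b)|H|\geq|H|$.

Let $C\subset H$ have order $p$. Over the principal ideal ring $k[C]\cong k[u]/(u^p)$, the map $\phi$ goes from a free module to a free module of strictly smaller rank. Its Smith normal form has a zero column, so $V=\ker\phi$ has $k[C]$ as a direct summand.
\end{proof}

If $V$ is norm-null, then $e(H)\leq0$ for all $H\neq1$. Every $g\neq1$ thus has only finitely many fixed points on the scheme $Z$ of Proposition \ref{bertini}, and the action on $\widehat{\mathcal O}_{Z,0}\cong k\pow{x_1,\ldots,x_n}$ is free. This proves that (1) implies (2).

\section{Free actions in mixed characteristic}\label{mixed}

The remaining implication of Theorem \ref{main1} is the following.

\begin{proposition}\label{lift}
Given a free action of $G$ on $S=k\pow{x_1,\ldots,x_n}$, there is a free action with the same tangent representation on a regular germ of mixed characteristic.
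\end{proposition}

We use Newton's lemma in its standard form. Let $(A,\m)$ be a complete Noetherian local domain, $f\in A\pow{X_1,\ldots,X_n}^n$ and $a\in\m^{\oplus n}$. Suppose that $j=\det Df(a)$ is non-zero, and that $f(a)\equiv0$ modulo $j^2\mathfrak c$ for an ideal $\mathfrak c\subset\m$. Then $f$ has a unique zero congruent to $a$ modulo $j\m$, and this zero is congruent to $a$ modulo $j\mathfrak c$. (Substitute $X=a+jY$, factor out $jDf(a)$, and apply the formal inverse function theorem.)

\begin{proof}
We first find a system of parameters $u_1,\ldots,u_n\in S^G$ whose Jacobian $J=\det(\partial u_i/\partial x_j)$ is non-zero. As $S$ is generically \'etale over $S^G$, there are $v_1,\ldots,v_n\in S^G$ with $dv_1\wedge\cdots\wedge dv_n\neq0$. Take a system of parameters $w_1,\ldots,w_n$ of $S^G$ and a non-zero $c\in S^G$ with $c^p\in\m\cdot(w_1^p,\ldots,w_n^p)$. Then $u_i=w_i^p+c^pv_i$ will do.

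The ring $S$ is finite and free over $k\pow{u_1,\ldots,u_n}$. Let $\Delta=D(u_1,\ldots,u_n)$ be the norm of $x_1J$. It is a non-zero invariant element of $\m$ which is divisible by $J$, and hence by every $gJ$. Choose $r\geq1$ such that $\m^r\subset I_g$ for all $g\neq1$, and put $N=r+3$. Lift the $u_i$ and $D$ to power series $\tilde u_i$ and $\tilde D$ over $W$ without constant term, and define
\[ S'=W\pow{x_1,\ldots,x_n}/\bigl(p-\tilde D(\tilde u(x))^N\bigr),\qquad \delta=\tilde D(\tilde u(x))\in S'. \]
Then $(S',\m')$ is a regular germ with parameters $x_1,\ldots,x_n$. It has mixed characteristic, since $S'/(p)=S'/(\delta^N)=S/(\Delta^N)$ has dimension $n-1$.

For $g\in G$, choose a tuple $a_g$ in $S'$ lifting $(gx_1,\ldots,gx_n)$ modulo $\delta^N$. It solves the equations
\begin{equation}\label{newton}
\tilde u(X)=\tilde u(x)
\end{equation}
modulo $\delta^N$. The Jacobian $j$ at $a_g$ reduces to $gJ$, so $\delta\in(j,\delta^N)$, and therefore $j$ divides $\delta$. By Newton's lemma, \eqref{newton} has a solution $b_g\equiv a_g$ modulo $\delta^{N-2}$, and this is the only solution congruent to $a_g$ modulo $\delta^2$.

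The substitution $x\mapsto b_g$ preserves $\tilde u(x)$, and hence the defining equation of $S'$. It thus gives a local endomorphism $\sigma_g$ of $S'$ which fixes $\delta$ and induces $g$ modulo $\delta^{N-2}$. The uniqueness statement shows that $\sigma_1=\mathrm{id}$ and $\sigma_g\sigma_h=\sigma_{gh}$.

We have obtained an action on $S'$, together with an equivariant isomorphism $S'/\m'^{r+1}\cong S/\m^{r+1}$. The tangent representations therefore agree. Moreover $\m'^r\subset I_{\sigma_g}+\m'^{r+1}$ for $g\neq1$, so the action is free by Nakayama's lemma.
\end{proof}

\section{Surface singularities I}\label{surf1}

We now turn to Theorem \ref{main2}. If $\ploc(S)=1$ for a two-dimensional germ $S$, then by Kummer theory the class group $\Cl(S)$, which is the Picard group of the punctured spectrum, has no torsion of order prime to $p$. That (3) implies (1) is therefore a special case of the following.

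\begin{theorem}\label{main3}
Suppose that $G$ acts freely on a two-dimensional germ $S$, and that $\Cl(S)$ has no $\ell$-torsion for any prime $\ell\neq p$. Then $G$ has a two-dimensional semiregular representation.
\end{theorem}

We keep these hypotheses for the whole section. Let $\pi:X\to\spec S$ be an equivariant resolution whose reduced exceptional fibre $Y$ is a simple normal crossings divisor. One is obtained from the minimal resolution \cite{Lip78} by repeatedly blowing up $G$-orbits of closed points. The next lemma is a standard consequence of the description of class groups in \cite{Lip69}, and we include the argument.

\begin{lemma}\label{tree}
The divisor $Y$ is a tree of projective lines, and $\Cl(S)$ is killed by a power $q$ of $p$.
\end{lemma}

\begin{proof}
Let $\Pic^0(X)$ be the group of line bundles of degree zero on every component of $Y$. As the intersection form is negative definite, $\Pic^0(X)\to\Cl(S)$ is injective with finite cokernel. Choose an effective cycle $Z$ with support $Y$ such that $-Z$ is ample enough for $H^1(Z,\mathcal O(-jZ))$ to vanish for all $j\geq1$. By Grothendieck's existence theorem, $\Pic(X)=\Pic(Z)$. Hence $\Pic^0(X)\to\Pic^0(Y)$ is surjective, and its kernel is killed by a power of $p$.

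It follows that $\Pic^0(Y)$ has no $\ell$-torsion for $\ell\neq p$. But this group is an extension of the product of the Jacobians of the components by a torus, whose rank is the first Betti number of the dual graph. Both must therefore be trivial, and the lemma follows.
\end{proof}

A finite group acting on a tree fixes a vertex or an edge. After blowing up a node if necessary, we may therefore choose a $G$-stable component $E\cong\mathbb P^1_k$ of $Y$. Our representation will be a lift of the resulting map $G\to\PGL_2(k)$. Two observations will be used repeatedly.
\begin{itemize}
\item[(A)] A subgroup fixing a point of $E$ preserves the tangent line to $E$ there. It is thus an extension of an abelian $p'$-group by a $p$-group.
\item[(B)] The kernel of $G\to\PGL_2(k)$ acts on the conormal bundle of $E$ by a character. This character is invariant under conjugation by $G$, and its kernel is a $p$-group.
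\end{itemize}

\subsection{Intersection numbers}

By a \emph{branch} we mean a prime divisor on $\spec S$. For effective divisors $D,D'$ without common branches, write $qD=\dv f$ and $qD'=\dv f'$, and put
\[ D\cdot D'=q^{-2}\,\mathrm{length}\,S/(f,f')\in\Z[1/p]. \]
Since $S$ is Cohen--Macaulay this pairing is bilinear. For a branch $J$ it is given by $D\cdot J=q^{-1}\mathrm{ord}_J(f)$, where $\mathrm{ord}_J(f)$ is the valuation of the restriction of $f$ to the normalisation of $J$. Equivalently, $D\cdot J=\pi^*D\cdot\tilde J$, where $\pi^*D=q^{-1}\dv_Xf$ and $\tilde J$ is the strict transform. When $p$ is odd, these numbers have a well-defined parity.

\begin{lemma}\label{parity}
Suppose that $p$ is odd, and let $s\in G$ be an involution.
\begin{enumerate}
\item If $K\neq K'$ are $s$-stable branches, then $K\cdot K'$ is odd.
\item If $J$ is a branch with $J\neq sJ$, then $J\cdot sJ$ is even.
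\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be an $s$-stable effective divisor and write $qD=\dv f$. Then $sf=uf$ for a unit $u$ with $u\cdot su=1$. The residue $\varepsilon(D)=\pm1$ of $u$ is independent of $f$, and is multiplicative in $D$. Clearly $\varepsilon(J+sJ)=1$ for every branch $J$, and if $sh=\pm h$ then $\varepsilon(\dv h)=\pm1$, with the same sign.

Replacing $f$ by its unit multiple $f+\varepsilon(D)sf$, we may assume that $sf=\varepsilon(D)f$. Let $K$ be an $s$-stable branch not contained in $D$. By freeness $s$ acts non-trivially on the normalisation of $K$, and hence by $-1$ on its cotangent line. Looking at the leading term of $f$ along $K$, we get
\begin{equation}\label{sign}
\varepsilon(D)=(-1)^{D\cdot K}.
\end{equation}

Now let $K$ be any $s$-stable branch. By freeness, some $h=a-sa$ does not vanish on $K$, and $\dv h\cdot K$ is odd by \eqref{sign}. The divisor $\dv h$ is a sum of stable branches and of pairs $J+sJ$, and each such pair meets $K$ evenly. So $K\cdot K_0$ is odd for some stable branch $K_0\neq K$. Applying \eqref{sign} again gives $\varepsilon(K)=-1$, and (1) follows.

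For (2), write $qJ=\dv f$ and $f=f_++f_-$ with $sf_\pm=\pm f_\pm$. The ideal $(f_+,f_-)=(f,sf)$ is $\m$-primary, so $q^2J\cdot sJ=\dv f_+\cdot\dv f_-$. As $\varepsilon(\dv f_+)=1$, the number of stable branches in $\dv f_+$, counted with multiplicity, is even. Each of them meets $\dv f_-$ oddly by \eqref{sign}, while each pair of branches exchanged by $s$ meets $\dv f_-$ evenly.
\end{proof}

Since $Y$ is a tree, there is an equivariant retraction $Y\to E$, which sends each connected component of $\overline{Y\setminus E}$ to the point where it meets $E$. The strict transform of a branch $J$ meets $Y$ in a single point, and we let $\tau(J)\in E(k)$ be the image of this point. The following product formula is familiar from the theory of linking numbers in graph manifolds \cite{EN85}.

\begin{lemma}\label{product}
There exist $c\in\Q$ and a $G$-invariant $\Q$-valued function $m$ on branches such that $J\cdot J'=c\,m(J)m(J')$ whenever $\tau(J)\neq\tau(J')$.
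\end{lemma}

\begin{proof}
Let $E_i$ be the components of $Y$ other than $E$. For a divisor $D$ on $X$, let $D^\circ$ be the unique $\Q$-divisor $D+\sum a_iE_i$ orthogonal to all of the $E_i$. If $m(J)$ is the coefficient of $E$ in $\pi^*J$, then $\pi^*J=\tilde J^\circ+m(J)E^\circ$.

The divisor $\tilde J^\circ$ is supported on $\tilde J$ and the $E_i$ retracting to $\tau(J)$. Hence $\tilde J^\circ\cdot\tilde J'^\circ=0$ when $\tau(J)\neq\tau(J')$. Since pullbacks are orthogonal to exceptional divisors, we find
\[ J\cdot J'=\pi^*J\cdot\tilde J'^\circ=m(J)\,E^\circ\cdot\tilde J'^\circ=-m(J)m(J')\,(E^\circ)^2. \qedhere \]
\end{proof}

Together, these give our replacement for Milnor's theorem.

\begin{proposition}\label{milnor}
Suppose that $p$ is odd, and that an involution $s\in G$ acts non-trivially on $E$, with fixed points $a,a'$. Then at least one of $a,a'$ is fixed by every involution in $G$.
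\end{proposition}

\begin{proof}
Choose parameters $x,y$ on $X$ at $a$ with $sx=-x$ and $sy=\pm y$. According to the sign, the curves $y=\lambda x^2$ or $y=\lambda x$ are $s$-stable for all Teichm\"uller representatives $\lambda\in W^\times$. They are regular and pairwise distinct, so one of them is not exceptional. This gives an $s$-stable branch $K$ with $\tau(K)=a$, and in the same way we find $K'$ with $\tau(K')=a'$.

Suppose that there are involutions $t,t'$ with $ta\neq a$ and $t'a'\neq a'$. By Lemma \ref{product},
\[ (K\cdot K')^2=(K\cdot tK)\,(K'\cdot t'K'). \]
By Lemma \ref{parity} the left hand side is odd and the right hand side is even, which is absurd.
\end{proof}

\subsection{Construction of the representation}

\begin{lemma}\label{sylow}
For $\ell\neq p$, the Sylow $\ell$-subgroups of $G$ are cyclic or generalised quaternion.
\end{lemma}

\begin{proof}
We have to exclude a subgroup $A\cong(\Z/\ell\Z)^2$. If $A$ acts faithfully on $E$, then $\ell=2$, and each involution in $A$ exchanges the two fixed points of any other. This contradicts Proposition \ref{milnor}. So $A$ acts on $E$ through a cyclic group, and has a fixed point on $Y$.

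At any such fixed point, choose parameters $x,y$ which are eigenvectors for $A$. The two characters form a basis of the dual of $A$, so each of the curves $x=0$ and $y=0$ is fixed pointwise by a subgroup of order $\ell$. By freeness both are components of $Y$. On each of them $A$ acts through a group of order $\ell$, and so has exactly two fixed points.

The fixed points of $A$ on $Y$ are therefore the edges of a non-empty subgraph of the dual graph in which every vertex has valency two. A finite tree has no such subgraph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If $G$ fixes a point of $E$, then by (A) and Lemma \ref{sylow} it has a character $\chi$ whose kernel is a $p$-group, and we can take $\chi\oplus\chi$. Assume from now on that $G$ fixes no point of $E$. By Lemma \ref{sylow}, for each $\ell\neq p$ the subgroups of order $\ell$ are all conjugate.

We claim that if $p$ is odd, then the involutions act trivially on $E$. If not, every $2$-subgroup acts faithfully on $E$. By Proposition \ref{milnor}, the $G$-stable set of points fixed by all involutions has one or two elements. By our assumption it has two, which are exchanged by some $t\in G$, and we may take $t$ to have order a power of $2$. An automorphism of $\mathbb P^1$ exchanging two points has order two. So $t$ is an involution which moves both points, a contradiction.

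Next we lift $G\to\PGL_2(k)$ to a representation $\rho:G\to\GL_2(k)$. If $p=2$ this is possible because $\SL_2(k)\to\PGL_2(k)$ is bijective. If $p$ is odd, the obstruction is a $2$-torsion class in $H^2(G,k^\times)$. It vanishes since cyclic and generalised quaternion groups have trivial Schur multiplier.

Let $g$ have prime order $\ell\neq p$. We will show that, after twisting $\rho$ by a character of $\ell$-power order, $\rho(g)$ does not have the eigenvalue $1$. Such a twist has no effect on elements of other prime orders, so carrying this out for each $\ell$ in turn will finish the proof. Let $T$ be a Sylow $\ell$-subgroup containing $g$.

\emph{Suppose that $\ell$ is odd.} If the normaliser of $T$ centralises $T$, then $G$ retracts onto $T$ by Burnside's transfer theorem. A twist can then multiply $\rho(g)$ by any $\ell$th root of unity, and at most two of these $\ell\geq3$ choices are bad.

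Otherwise, the normaliser induces a non-trivial automorphism of $T$ of order prime to $\ell$, so $g$ is conjugate to $g^j$ for some $j\not\equiv1\bmod\ell$. If $\rho(g)$ had eigenvalues $1$ and $\beta$, then taking determinants would give $\beta=\beta^j$, whence $\rho(g)=1$. By (B), $g$ would then act on the conormal bundle of $E$ by a primitive $\ell$th root of unity $\zeta$ with $\zeta=\zeta^j$. This is impossible, so no twist is needed.

\emph{Suppose that $\ell=2$.} By the claim, $\rho(g)=\pm1$. If $T$ is cyclic, then $G$ again retracts onto $T$, and a twist makes $\rho(g)=-1$. If not, then $g$ is the commutator of two generators of a quaternion subgroup of order $8$. Were $\rho(g)=1$, this subgroup would have abelian image in $\GL_2(k)$, and would fix a point of $E$. This contradicts (A), so $\rho(g)=-1$.
\end{proof}

\section{Surface singularities II}\label{surf2}

It remains to show that (1) implies (2) in Theorem \ref{main2}. Let $V$ be a two-dimensional semiregular representation. If $p$ is odd, then $V$ has no room for a Jordan block of size $p$, so it is norm-null. Theorem \ref{main1} and purity then give what we want, including the final assertion of Theorem \ref{main2}. For $p=2$ we prove the following instead.

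\begin{proposition}\label{two}
If $p=2$, then $G$ acts freely on a germ of the form $k\pow{x,y,z}/(z^2+f(x,y))$.
\end{proposition}

This suffices, since such a germ is purely inseparable over $k\pow{x,y}$ and so has trivial local fundamental group. The idea is to start from an action on a smooth germ with only very mild fixed curves, and to remove them by passing to a double cover which is extremely close to being inseparable.

Take $Z$ as in Proposition \ref{bertini}, and set $S=\widehat{\mathcal O}_{Z,0}\cong k\pow{x,y}$ and $R=S^G$. Let $\mathcal I$ be the set of involutions acting non-trivially on $V$. By Lemma \ref{expdim}, the only non-trivial stabilisers occurring on a locus of positive dimension are the groups $\langle s\rangle$ with $s\in\mathcal I$. In particular $G$ acts faithfully on $S$, and $I_g$ is $\m$-primary for $g\notin\mathcal I\cup\{1\}$.

For $s\in\mathcal I$ we can choose regular parameters of the form $\xi,s\xi$. Then $I_s$ is the prime $\fq_s$ generated by $t_s=\xi+s\xi$, its inertia group is $\langle s\rangle$, and
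\begin{equation}\label{swap}
S^{\langle s\rangle}=k\pow{t_s,\xi\cdot s\xi},\qquad S=S^{\langle s\rangle}\oplus S^{\langle s\rangle}\xi.
\end{equation}
The ring $S^{\langle s\rangle}$ is \'etale over $R$ at $(t_s)$, and $S$ is \'etale over $R$ at every height one prime other than the $\fq_s$. It follows that for \emph{every} height one prime $\fq$ of $S$, the ring $R$ contains a uniformiser of $S_\fq$.

\begin{lemma}\label{function}
There exists $f\in R\cap\m^2$ such that $(\partial f/\partial x,\partial f/\partial y)$ is $\m$-primary.
\end{lemma}

\begin{proof}
Put $\Lambda=R\cap\m^2$. For every height one prime $\fq$ of $S$, some element of $\Lambda$ has non-zero differential modulo $\fq$. Indeed, since $k$ is perfect, a uniformiser of $S_\fq$ lying in $R$ has this property, and we can multiply it by the square of a non-unit in $R\setminus\fq$. Similarly, the differentials of elements of $\Lambda$ span the cotangent space at the generic point.

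Choose $f_2\in\Lambda$ with $df_2\neq0$. Avoiding finitely many proper $k$-subspaces of $\Lambda$, choose $f_1\in\Lambda$ such that $df_1\wedge df_2\neq0$, and such that $df_1$ is non-zero along each curve on which $df_2$ vanishes. Any curve on which $d(f_1+\lambda f_2)$ vanishes is one of the finitely many on which $df_1\wedge df_2$ does, and each of these excludes at most one $\lambda\in k$. Take $f=f_1+\lambda f_2$ for any other $\lambda$.
\end{proof}

\begin{lemma}\label{cocycle}
For every $N$ there exist a cocycle $(c_g)\in Z^1(G,S)$ and elements $\epsilon\in R\cap\m^N$ and $b\in\m^N$ such that $c_s\notin\fq_s$ for all $s\in\mathcal I$, and
\[ c_g^2+\epsilon c_g=gb+b\quad\text{for all }g\in G. \]
\end{lemma}

\begin{proof}
The finite $R$-module $M=H^1(G,S)$ vanishes wherever $S$ is \'etale over $R$. Its support therefore contains only the closed point and the primes $\fp=\fq_s\cap R$.

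Let us compute $M$ at such a prime. Write $A$ for the strict henselisation of $R_\fp$. The $G$-module $S\otimes_RA$ is induced from the $\langle s\rangle$-module $B$, where $B$ is the strict henselisation of $S_{\fq_s}$. By \eqref{swap} we have $B=A\oplus A\xi$, and $t_s$ is a uniformiser of $A$. Shapiro's lemma gives
\[ M\otimes_RA=H^1(\langle s\rangle,B)=A/(1+s)B=A/(t_s), \]
the isomorphism sending a cocycle $(c_g)$ to $c_s$. Thus $M_\fp$ is a one-dimensional vector space over the residue field $\kappa(\fp)$, and a cocycle generates it if and only if $c_s\notin\fq_s$.

As $k$ is infinite, there is a class $\gamma\in M$ which is non-zero in all of these $M_\fp$. Squaring is additive and equivariant on $S$, so it defines a class $\gamma^2\in M$, which is a multiple of $\gamma$ in each $M_\fp$. Since $\prod\kappa(\fp)$ is the total ring of fractions of $R/\bigcap\fp$, there are $a,\epsilon\in R$, with $a$ outside every $\fp$, such that $a\gamma^2-\epsilon\gamma$ is supported at the closed point. After multiplying $a$ and $\epsilon$ by a high power of a non-unit $d\in R$ lying outside every $\fp$, we get $a\gamma^2=\epsilon\gamma$.

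Hence $(a\gamma)^2=\epsilon\cdot a\gamma$, and any cocycle $(c_g)$ representing $a\gamma$ satisfies the required identity for some $b\in S$. Finally, replace $(c_g,\epsilon,b)$ by $(d^Nc_g,d^N\epsilon,d^{2N}b)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
Take $f$ as in Lemma \ref{function}. The Tjurina algebra of $z^2+f$ has finite length, so this series defines an isolated, and hence normal, hypersurface singularity. In any characteristic, a series with finite Tjurina number is finitely determined for contact equivalence \cite{BGM12}. That is, there is an $N\geq2$ such that adding terms of order at least $N$ to $z^2+f$ does not change the isomorphism class of the quotient ring. Apply Lemma \ref{cocycle} with this $N$, and put
\[ T=S[z]/(z^2+\epsilon z+b+f)\cong k\pow{x,y,z}/(z^2+f). \]
By the cocycle condition, the rule $gz=z+c_g$ extends the action of $G$ from $S$ to $S[z]$. We have
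\[ g(z^2+\epsilon z+b+f)=z^2+\epsilon z+(c_g^2+\epsilon c_g+gb)+f=z^2+\epsilon z+b+f, \]
so $G$ acts on $T$. The ideal of the fixed scheme of $g$ in $T$ contains $I_g+(c_g)\subset S$. For $g\neq1$ the latter is $\m$-primary, either because $I_g$ already is, or because $g\in\mathcal I$ and $c_g\notin\fq_g=I_g$. As $T$ is finite over $S$, the action is free.
\end{proof}

This completes the proof of Theorem \ref{main2}.

\begin{remark}
For odd $p$, the same finite groups occur in equal and in mixed characteristic. In mixed characteristic $(0,2)$, our results show that a two-dimensional semiregular representation is necessary, and that one on which all involutions act trivially is sufficient. We do not know whether all of the remaining groups occur there, as the construction in this section relies on inseparability.
\end{remark}

\end{document}
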